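\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\def\cH{\mathcal H}\def\cN{\mathcal N}\def\cZ{\mathcal Z}\def\cP{\mathcal P}
\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cL{\mathcal L}\def\cD{\mathcal D}
\def\fa{\mathfrak a}\def\fe{\mathfrak e}\def\sk{\mathsf k}\def\sm{\mathsf m}\def\sh{\mathsf h}
\def\id{\mathrm{id}}\def\ph{\varphi}\def\tO{\widetilde O}
\def\la{\langle}\def\ra{\rangle}

\title{Reduced Density Matrices in the Gross--Pitaevskii Regime\\ from Zero Temperature through the Critical Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the one- and two-particle reduced density matrices of the canonical Gibbs state of $N$ bosons on $\mathbb T^3$ in the Gross--Pitaevskii regime, to second order in trace norm. The expansion is uniform from zero temperature up to any fixed multiple of the critical temperature, the critical point included. It holds for every repulsive radial interaction of finite range, hard spheres included. The correction to the ideal gas is given by Lee and Yang's version of Bogoliubov theory. This answers a question of Brennecke, Lee and Nam, who treated fixed temperatures and potentials in $L^3$.
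\end{abstract}

\section{Introduction}

In the Gross--Pitaevskii regime, $N$ bosons on the unit torus $\Lambda=\mathbb R^3/\mathbb Z^3$ have the Hamiltonian
\begin{equation}
H_N=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j}N^2V(N(x_i-x_j)),
\end{equation}
defined as a quadratic form on the symmetric subspace of $L^2(\Lambda^N)$. We take $V:\mathbb R^3\to[0,\infty]$ measurable, radial and compactly supported, so hard cores are allowed. Its scattering length $\fa$ is given by
\[
8\pi\fa=\inf\Big\{\int_{\mathbb R^3}2|\nabla f|^2+V|f|^2:\ f(x)\to1\text{ as }|x|\to\infty\Big\}.
\]
The Gibbs state at temperature $T=1/\beta$ is $\rho_N=e^{-\beta H_N}/\tr e^{-\beta H_N}$. We normalize its reduced density matrices as
\[
\gamma^{(1)}=N\tr_{2,\dots,N}\rho_N,\qquad \gamma^{(2)}=N(N-1)\tr_{3,\dots,N}\rho_N .
\]
The plane waves $\ph_p(x)=e^{ipx}$, $p\in\Lambda^*=2\pi\mathbb Z^3$, diagonalize $\gamma^{(1)}$, with eigenvalues $\gamma_p$.

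At $T=0$, Lieb and Seiringer \cite{LS} proved condensation into $\ph_0$, and Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS} confirmed Bogoliubov's predictions \cite{Bog} for the excitation spectrum and the depletion. Building on \cite{BBCS}, Brennecke, Lee and Nam \cite{BLN} found $\gamma^{(1)}$ and $\gamma^{(2)}/N$ up to $o(1)$ in trace norm, for fixed $T$ and $V\in L^3$.

The phase transition takes place at the much higher temperature $T_c=4\pi(N/\zeta(3/2))^{2/3}$. On this scale, Deuchert and Seiringer \cite{DS} showed that $\gamma^{(1)}$ agrees with the ideal gas up to $O(N^{1-\sigma})$ for a small $\sigma>0$; see \cite{DSY} for trapped gases. Finding the second order term for $T\sim T_c$ was posed as an open question in \cite{BLN}. Lee and Yang \cite{LY} predicted that Bogoliubov theory remains valid if the density is replaced by the condensate density. For the grand canonical mean-field gas this was proved by Deuchert, Nam and Napi\'orkowski \cite{DNN}; see also \cite{DNR}. In the Gross--Pitaevskii regime, the only second order results for $T\sim T_c$ that we know of are the free energy upper bounds in \cite{BDS,CD}. In the thermodynamic limit, the recent preprints \cite{OAI} address the momentum distribution of the ground state and condensation at small positive temperature.

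To state our result, let $\gamma_p^\id$ be the occupation numbers of the canonical ideal gas with the same $N$ and $T$. Put $N_0=\gamma_0^\id$ and $\xi=N_0/N$. For $p\in\Lambda_+^*=\Lambda^*\setminus\{0\}$ define
\begin{equation}\label{eq:coef}
\begin{gathered}
\epsilon_p=\sqrt{|p|^4+16\pi\fa\xi|p|^2},\qquad
\alpha_p=-\frac{4\pi\fa\xi}{\epsilon_p}\coth\frac{\beta\epsilon_p}2,\\
b_p=\frac{|p|^2+8\pi\fa\xi}{2\epsilon_p}\coth\frac{\beta\epsilon_p}2-\frac12\coth\frac{\beta|p|^2}2,
\end{gathered}
\end{equation}
and set $b_0=-\sum_{p\neq0}b_p$. Let $\mathrm{Ex}$ exchange the two factors of $L^2(\Lambda)\otimes L^2(\Lambda)$.

\begin{theorem}\label{thm:main}
There is a universal $c>0$ with the following property. Let $V:\mathbb R^3\to[0,\infty]$ be measurable, radial and compactly supported, with $\fa>0$, and let $T_*>0$. Then there is $C$ such that for all $N\ge C$ and all $0<T\le T_*N^{2/3}$,
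\begin{equation}\label{eq:main1}
\tr\Big|\gamma^{(1)}-\sum_{p\in\Lambda^*}(\gamma_p^\id+b_p)|\ph_p\ra\la\ph_p|\Big|\le CN^{-c}(1+T)
\end{equation}
and
\begin{equation}\label{eq:main2}
\begin{split}
\tr\Big|&\gamma^{(2)}-(1+\mathrm{Ex})\,\gamma^{(1)}\otimes\gamma^{(1)}+\gamma_0(\gamma_0+1)|\ph_0\otimes\ph_0\ra\la\ph_0\otimes\ph_0|\\
&-N_0\sum_{p\in\Lambda_+^*}\alpha_p\big(|\ph_p\otimes\ph_{-p}\ra\la\ph_0\otimes\ph_0|+\mathrm{h.c.}\big)\Big|\le CN^{1-c}(1+T).
\end{split}
\end{equation}
\end{theorem}

Inserting \eqref{eq:main1} into \eqref{eq:main2} makes the second formula explicit, with an error of the same order. For fixed $T$ we recover the theorem of \cite{BLN}, now with a rate and without any integrability assumption on $V$.\footnote{The formulas in the arXiv version of \cite{BLN} need two small corrections. The thermal terms lack a factor $1/\epsilon_p$, and the weight of $\ph_0\otimes\ph_0$ is lowered by twice, not four times, the number of excitations.} For $T\to\infty$ we obtain
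\[
\gamma_0=N_0+T\sum_{p\in\Lambda_+^*}\frac{8\pi\fa\xi}{|p|^2(|p|^2+16\pi\fa\xi)}+o(T).
\]
So at a fixed ratio $T/T_c\in(0,1)$ the repulsion adds of order $N^{2/3}$ particles to the condensate. In the critical window, where $N_0\sim N^{2/3}$, and above it, $\gamma^{(1)}$ agrees with the ideal gas up to $O(N^{2/3-c})$. In particular, the transition is not displaced on the scale of its own width. Our exponent $c$ is very small, and we do not resolve the expected shift of $T_c$ of relative size $N^{-2/3}$.

The proof uses no unitary renormalization and no second order expansion of the free energy. We show that Bogoliubov's quasi-particle operators approximately solve the Heisenberg equation in a thermal norm, and then read off their correlations from the KMS condition. Section \ref{sec:pre} gives pointwise bounds on correlation functions. These come from Feynman--Kac domination, in the tradition of \cite{Gin,SU}, and from a bound on the canonical chemical potential that is valid for hard cores. In Section \ref{sec:eom} we renormalize and linearize the equation of motion. High momenta are handled by an approximate Gaussian integration by parts for the Husimi measure, an object familiar from the derivation of classical field theories \cite{LNR}. Low momenta are handled by applying \cite{DS} to states with one or two particles removed. Sections \ref{sec:one} and \ref{sec:two} prove \eqref{eq:main1} and \eqref{eq:main2}.

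\section{Preliminary Results}\label{sec:pre}

Let $V$ be supported in $\{|x|\le R\}$. We assume that $V$ is bounded, and prove the theorem with constants that depend only on $R$, $T_*$ and a lower bound for $\fa$. This suffices: for fixed $N$ and $T$, the Gibbs states and scattering lengths of $\min(V,j)$ converge to those of $V$ as $j\to\infty$, by monotone convergence of forms.

Throughout, $N$ is large and
\[
g=8\pi\fa,\qquad \Theta=1+T,\qquad \kappa=(\log N)^5,\qquad v=N^2V(N\,\cdot).
\]
We write $A\lesssim B$, or $A=\tO(B)$, if $|A|\le C_\varepsilon N^\varepsilon B$ for every $\varepsilon>0$. We write $K\approx x$ if $K$ is the least power of two with $K\geq x$. The heat kernel on $\Lambda$ is $\sk_t$, and $\sk_t^x=\sk_t(\cdot-x)$. It satisfies $\sk_t\le C(1+t^{-3/2})$.

\subsection{Fock Space Formalism}

On the bosonic Fock space, let $a_p=a(\ph_p)$ and $a_x=\sum_pe^{ipx}a_p$. The indices $x,y,w$ are positions, while $k,l,p,q$ and $0$ are momenta. For $X\in\Lambda^j$ and $\phi$ on $\Lambda^j$ put $a_X=a_{x_1}\cdots a_{x_j}$ and $a(\phi)=\int\bar\phi(X)a_X\,dX$. Let $\cN_p=a_p^*a_p$, and let $\cN$, $\cN_+$ and $\cN_{>K}$ be its sums over all $p$, over $p\ne0$ and over $|p|_\infty>K$. We set
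\[
H=\sum_pp^2\cN_p+\frac12\iint v(x-y)a_x^*a_y^*a_ya_x,\qquad \cH=H-\kappa\cN,\qquad \Omega=e^{-\beta\cH/2}.
\]
We use all sectors with $n\le N$ particles, always with the same $v$. On the $n$-particle sector, $\tr_n$ is the trace and $\la\cdot\ra_n$ is the Gibbs expectation. Moreover
\[
Z_n=\tr_ne^{-\beta H},\qquad \cZ_n=e^{\beta\kappa n}Z_n,\qquad \gamma_p(n)=\la\cN_p\ra_n=\gamma_{-p}(n).
\]
For $0\le\tau\le\beta/2$ define
\[
\|A\|_n^2=\cZ_n^{-1}\tr_nA^*A,\qquad \|A\|_{n,\tau}=\|e^{-\tau\cH}Ae^{-(\beta/2-\tau)\cH}\|_n .
\]
The second norm is log-convex in $\tau$. Hence, if $A$ lowers the particle number by $j$,
\begin{equation}\label{eq:logconv}
\|A\|_{n,\tau}^2\le\max\Big\{\la A^*A\ra_n,\ \frac{\cZ_{n-j}}{\cZ_n}\la AA^*\ra_{n-j}\Big\}.
\end{equation}
If $j=0$, then also $\|A^*\|_{n,\tau}=\|A\|_{n,\beta/2-\tau}$.

\subsection{Feynman--Kac Bounds}

Write $A\preceq B$ if $B-A$ preserves pointwise positivity in position space, and $|A|\preceq B$ if $|A\Psi|\le B|\Psi|$ pointwise. Traces and Hilbert--Schmidt norms respect these relations. Let $h_j$ be the $j$-body Hamiltonian with interaction $v$ on the unsymmetrized space $L^2(\Lambda^j)$. Let $Q_t^{(j)}=e^{-t(h_j-\Delta_w)}-e^{-th_{j+1}}\succeq0$, where $w$ is the last variable. Then for $X\in\Lambda^j$,
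\begin{equation}\label{eq:FK}
\begin{split}
0&\preceq e^{j\kappa t}e^{-t\cH}a(e^{-th_j}\delta_X)-a_Xe^{-t\cH}\\
&\preceq e^{(j+1)\kappa t}\int Q^{(j)}_t(X,w;X',w')\,a_w^*e^{-t\cH}a_{X'}a_{w'}\,dw\,dX'dw'.
\end{split}
\end{equation}
Indeed, in the Feynman--Kac formula the difference carries the factor $1-e^{-\sum_iU_i}$, where $U_i\geq0$ is the integrated interaction between the paths issued from $X$ and the $i$-th other path. Bound this factor by $\sum_i(1-e^{-U_i})$, and drop the remaining interactions of the $i$-th path. Since $\gamma^{(1)}$ has a non-negative kernel in each sector, and by the first inequality in \eqref{eq:FK},
\begin{equation}\label{eq:zero}
\gamma_p(n)\le\gamma_0(n),\qquad Z_n\gamma_0(n)\le Z_{n-1}(\gamma_0(n-1)+1).
\end{equation}

On functions of $x-y$, the operator $h_2$ acts as $h=-2\Delta+v$. Put $\omega_t=1-e^{-th}1$ and $\sm(t)=\int v\,e^{-th}1$. Note that $(Q^{(1)}_t1)(x,w)=\omega_t(x-w)$.

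\begin{lemma}\label{lem:two}
For $N^{-2}\le t\le1$ we have
\begin{equation}\label{eq:omega}
0\le\omega_t(x)\le\frac C{N|x|},\quad \|\omega_t\|_1=\int_0^t\sm\le\frac{Ct}N,\quad \|\omega_t\|_2^2\le\frac{C\sqrt t}{N^2},\quad \sm(t)\le\sm(t/4)\le\frac CN,
\end{equation}
and
\begin{equation}\label{eq:scatt}
\Big\|\int v(x-y)\,e^{-th_2}\delta_{(x,y)}\,dy-\frac gN\,\sk_t^x\otimes\sk_t^x\Big\|_{L^1(\Lambda^2)}\lesssim\frac1{N^2\sqrt t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ vanish for $|x|\le R/N$, equal one for $|x|\ge2R/N$, and be linear in $|x|$ in between. Then
\[
\int_0^t\sm=\la1,(1-e^{-th})1\ra\le2t\la\chi,h\chi\ra+2\|1-\chi\|_2^2\le C(t/N+N^{-3}).
\]
As $\sm(t)=\la1,he^{-th}1\ra$ decreases, the bound on $\sm$ follows.

Let $f_V$ solve $(-2\Delta+V)f_V=0$ with $f_V\to1$ at infinity. Then $\int Vf_V=g$, and $r^2f_V'(r)$ increases from $0$ to $\fa$. Let $1-f$ be $1-f_V(N\cdot)$ times a fixed smooth cutoff that equals one near the origin. We get
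\[
0\le1-f\le\frac C{N|x|},\qquad|\nabla f|\le\frac C{N|x|^2},\qquad|hf|\le\frac CN,\qquad\int vf=\frac gN .
\]
Thus $e^{-th}1\ge e^{-th}f\ge f-Ct/N$, which is the pointwise bound on $\omega_t$. The $L^2$ bound follows by splitting at $|x|=\sqrt t$.

For \eqref{eq:scatt}, let $|\phi|\le1$ on $\Lambda^2$ and $u_t=e^{t\Delta}\phi$, so that $|\nabla u_t|\le Ct^{-1/2}$. With $f=f(x-y)$, Duhamel's formula gives
\[
e^{-th_2}\phi-fu_t=e^{-th_2}(1-f)\phi-\int_0^te^{-t'h_2}\big[(hf)-2\nabla f\cdot(\nabla_x-\nabla_y)\big]u_{t-t'}\,dt'.
\]
Put $q_t=e^{-th}v$. The integral of the absolute value against $v(x-y)\,dy$ is at most
\[
\frac CN\int\frac{q_t}{|x|}+\frac CN\int_0^t\frac{dt'}{\sqrt{t-t'}}\int\frac{q_{t'}}{|x|^2}.
\]
For $t'\ge t_0=N^{-2}/2$, the bound $q_{t'}\le e^{t'\Delta}q_{t'/2}$ gives $\int q_{t'}|x|^{-j}\le CN^{-1}(t')^{-j/2}$ for $j=1,2$. Moreover $\int_0^{t_0}dt'\int q_{t'}|x|^{-2}=\int\omega_{t_0}|x|^{-2}\le C/N$. The total is therefore $\lesssim N^{-2}t^{-1/2}$. Finally, $|u_t(x,y)-u_t(x,x)|\le C/(N\sqrt t)$ on the support of $v(x-y)$.
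\end{proof}

\subsection{Chemical Potential and Correlation Functions}

\begin{proposition}\label{prop:mu}
We have $\cZ_0\le\cZ_1\le\dots\le\cZ_N$.
\end{proposition}

\begin{proof}
Let $\delta=N^{-2}$. We show by induction on $n$ that $\cZ_0\le\dots\le\cZ_n$ whenever $\beta\ge(2T_*N^{2/3})^{-1}+n\delta$. Assume this for some $n<N$. The constants below do not depend on $\kappa$ or $n$.

\emph{Step 1. For such $\beta$, $\la a_x^*a_y^*a_ya_x\ra_n\le C\kappa^{3/2}N^2$.}
Let $A_t=a(\sk_t^x)a(\sk_t^y)$. By translation invariance, $\la a^*(\phi)a(\phi)\ra_j\le N\|\phi\|_1^2$. Hence
\[
\la A_t^*A_t\ra_j\le N^2\sk_{2t}(0),\qquad\la[A_t,A_t^*]\ra_j\le4N\sk_{2t}(0)+2\sk_{2t}(0)^2 .
\]
By \eqref{eq:FK}, $A_te^{-t'\cH}\preceq e^{2\kappa t'}e^{-t'\cH}A_{t+t'}$. If $\beta\ge2/\kappa$, this gives $\|A_0\|_{n,0}\le e^2\|A_{1/\kappa}\|_{n,1/\kappa}$, and we conclude by \eqref{eq:logconv}. If $\beta<2/\kappa$, we iterate
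\[
\cZ_j\la A_t^*A_t\ra_j\le e^{2\kappa\beta}\cZ_{j-2}\la A_{t+\beta/2}A_{t+\beta/2}^*\ra_{j-2}
\]
until $t\in[1/\kappa,2/\kappa]$, normal ordering at each step. The commutators contribute at most $C(NT^{3/2}+T^3)\le CN^2$, and the last term at most $C\kappa^{3/2}N^2$.

\emph{Step 2. Double commutators.}
Let $a=a_0$, $G=e^{-\delta H}$, $G_{11}=[a,[G,a^*]]$, $G_2=[a,[a,G]]$ and $\cP=\sum_{i\ne j}e^{-N|x_i-x_j|}$. We claim that, on sectors with at most $N$ particles,
\begin{equation}\label{eq:G}
\pm G_{11}\le C\delta(1+\cP),\qquad G_2^*G_2\le C\delta^2N\cP .
\end{equation}
Take independent Brownian paths on $[0,\delta]$ with generator $\Delta$ and uniform starting points, consisting of a family $X$ and two further paths $Y,Y'$. Let $U$ be the integrated interaction within $X$. Let $U_Y$ and $U_{Y'}$ be those of $Y$ and $Y'$ with $X$, and $U_{YY'}$ that of $Y$ with $Y'$. Put
\[
\cD=e^{-U}\big(e^{-U_Y-U_{Y'}-U_{YY'}}-e^{-U_Y}-e^{-U_{Y'}}+1\big).
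\]
For $\Psi$ with $j$ particles, expanding the commutators gives
\begin{align*}
\la\Phi,G_{11}\Psi\ra&=\mathbb E\big[\bar\Phi(X_\delta)\Psi(X_0)e^{-U}(e^{-U_Y}-1)\big]+j\,\mathbb E\big[\bar\Phi(X_\delta,Y'_\delta)\Psi(X_0,Y_0)\cD\big],\\
\la\Phi,G_2\Psi\ra&=\sqrt{j(j-1)}\;\mathbb E\big[\bar\Phi(X_\delta)\Psi(X_0,Y_0,Y_0')\cD\big],
\end{align*}
where $X$ has $j$, $j-1$ and $j-2$ members, respectively. Say that two paths collide if at some time they are within distance $R/N$. With the corresponding indicator functions, $1-e^{-U_Y}\le\chi_Y$ and $|\cD|\le\chi_{YY'}+\chi_Y\chi_{Y'}$.

The indicator that two paths collide is at most $e^{R+N(d+d')}e^{-N|x-x'|}$. Here $d,d'$ are their diameters, and $x,x'$ may be either their initial or their final points. The diameters are independent of the initial points, and also of the final points, and $e^{Nd}$ has bounded moments. Now consider an expectation against $|\Psi|^2$ or $|\Phi|^2$. Averaging over a path on which the wave function does not depend turns $\chi_{YY'}$ into $CN^{-3}$, and $\chi_Y$ or $\chi_{Y'}$ into $CN^{-2}$. If the wave function depends on all paths involved, symmetry lets us replace $\chi_{YY'}$ by $C\cP/j^2$, and $\chi_Y$ or $\chi_{Y'}$ by $C\cP/j$. Cauchy--Schwarz, applied to each term separately, gives
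\begin{align*}
|\la\Phi,G_{11}\Psi\ra|&\le CN^{-2}\big(\|\Phi\|\|\Psi\|+\|\cP^{1/2}\Phi\|\|\cP^{1/2}\Psi\|\big),\\
|\la\Phi,G_2\Psi\ra|&\le C\big(N^{-3/2}+N^{-2}\sqrt j\big)\|\Phi\|\|\cP^{1/2}\Psi\|.
\end{align*}
This is \eqref{eq:G}.

\emph{Step 3. Adding a particle.}
Let $\beta-\delta$ be in the range of the induction hypothesis, and let $\Gamma=e^{-(\beta-\delta)H}/Z_n(\beta)$ on the $n$-particle sector. We have $Z_n(\beta/2)\le e^{CT^{3/2}}$ by comparison with the ideal gas, and $Z_n(\beta)\ge e^{-\beta\kappa n}$. By log-convexity in $\beta$,
\[
\tr\Gamma\le\big(Z_n(\beta/2)/Z_n(\beta)\big)^{2\delta/\beta}\le2 .
\]
Let $B=aa^*$ and $\cE(A)=\int_0^\infty e^{-tB}Ae^{-tB}dt$, so that $\cE(BA+AB)=A$. The map $A\mapsto2\cE(aAa^*)$ is completely positive, unital and trace non-increasing. It therefore contracts the Schatten norm of index $\beta/\delta$, and H\"older's inequality yields
\begin{equation}\label{eq:holder}
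(Z_{n+1}/Z_n)^{\delta/\beta}\ge2\tr\Gamma\cE(aGa^*)=1+\tr\Gamma\cE(2aGa^*-BG-GB).
\end{equation}
The commutation relations give
\[
2aGa^*-BG-GB=[B,[B,G]]+2G_{11}+2a^*G_{11}a-a^{*2}G_2-G_2^*a^2 .
\]
The first term contributes a non-negative amount, by an instance of the passivity of Gibbs states \cite{PW}. Indeed, put $B_t=Be^{-tB}$. The identity $(x-y)^2/(x+y)=2\int_0^\infty(xe^{-tx}-ye^{-ty})^2dt$ shows that $\cE([B,[B,G]])=2\int_0^\infty[B_t,[B_t,G]]\,dt$. In an eigenbasis of $H$,
\[
\tr\Gamma[B_t,[B_t,G]]=\sum_{i,j}|(B_t)_{ij}|^2(\Gamma_i-\Gamma_j)(G_i-G_j)\ge0 .
\]
For the other terms, let $\cP_+$ be obtained from the second quantized form of $\cP$ by replacing each $a_x$ with $a_x-a_0$. It commutes with $a$ and $a^*$, and $1+N\cP_+$ is comparable to $1+N\cP$ on $\{\cN\le N\}$. So \eqref{eq:G} holds with $\cP_++1/N$ in place of $\cP$, and Step 1 gives $\tr\Gamma(1+N\cP_+)\le C\kappa^{3/2}$. Consequently
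\begin{align*}
|\tr\Gamma\cE(G_{11}+a^*G_{11}a)|&\le C\delta\tr\Gamma(1+\cP_+)\le C\delta,\\
|\tr\Gamma\cE(a^{*2}G_2)|&\le C\delta\kappa^{3/4}\int_0^\infty\max_{1\le x\le N}xe^{-tx}\,dt\le C\delta\kappa^{3/4}\log N .
\end{align*}
The right side of \eqref{eq:holder} is thus at least $1-C\delta\kappa^{3/4}\log N\ge e^{-\delta\kappa}$. This means $\cZ_{n+1}\ge\cZ_n$.
\end{proof}

\begin{lemma}\label{lem:point}
Let $W$ be a product, in any order, of $r$ operators $a_x$ or $a_0$, of $r$ operators $a_y^*$ or $a_0^*$, and of factors $e^{-t\cH}$ whose times add up to $\beta$. Take its trace over a sector for which all intermediate particle numbers are at most $n\le N$. If the $i$-th annihilation operator is of the form $a_x$, let $t_i$ be the time separating it from the next $a_y^*$ to its right, cyclically. Let $t_i=\infty$ if there is none, or if the operator is $a_0$. Then
\[
0\le\tr W\lesssim\cZ_n\prod_{i=1}^r\big(N+t_i^{-3/2}\big),
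\]
uniformly in the positions.
\end{lemma}

\begin{proof}
We use induction on $r$. For $\phi\ge0$, \eqref{eq:FK} gives $a(\phi)e^{-t\cH}\preceq e^{\kappa t}e^{-t\cH}a(e^{t\Delta}\phi)$. Use this and cyclicity to move an operator $a_x$ to the right for a total time $1/\kappa$, possibly many times around the trace. No intermediate particle number increases.

Passing a creation operator at time $t$ produces a shorter product, multiplied by $\sk_t(x-y)$, or by $1$ in the case of $a_0^*$. In the shorter product the other $t_j$ have not decreased. The coefficients add up to at most $Cr(t_i^{-3/2}+1+T+T^{3/2})\le Cr(N+t_i^{-3/2})$, so these terms are covered by the induction hypothesis. In the remaining term we use $a(\sk^x_{1/\kappa})\preceq C\kappa^{3/2}a_0$.

Once all annihilation operators are $a_0$, move the operators $a_y^*$ to the left in the same way. Each produces at most $r(1+T)$ shorter products, with bounded coefficients. We are left with a product of $a_0$, $a_0^*$ and semigroups. Its trace is at most $N^r\cZ_n$, by H\"older's inequality and Proposition \ref{prop:mu}.
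\end{proof}

\subsection{The Ideal Gas and the Leading Order}

For the ideal gas,
\begin{equation}\label{eq:ideal}
\gamma_p^\id(n)=\sum_{m=1}^ne^{-m\beta p^2}Z_{n-m}^\id/Z_n^\id,\qquad N_0(n):=\gamma_0^\id(n).
\end{equation}
The sequence $Z_n^\id$ is non-decreasing and log-concave \cite{Suto}. So $Z^\id_{n-m}/Z^\id_n\le1$ increases with $n$, and so does $\gamma_p^\id(n)$. It follows that
\[
\sum_p|\gamma_p^\id(n)-\gamma_p^\id(n')|=|n-n'|,\qquad \gamma^\id_p(n)\le\gamma_p^{\rm gc}:=(e^{\beta p^2}-1)^{-1}\quad(p\ne0).
\]
We also note the elementary bounds
\begin{equation}\label{eq:bsize}
|b_p|\le C\xi\Theta|p|^{-4},\qquad|\alpha_p|\le C\xi\Theta|p|^{-2}\qquad(p\neq0).
\end{equation}

The following result is \cite[Theorem 1.1]{DS}, with the uniformity in temperature and potential stated in Remarks 1, 3 and 7 there. Let $\mathcal F(\Gamma)=\tr H\Gamma+T\tr\Gamma\log\Gamma$ and $F_n=-T\log Z_n$.

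\begin{proposition}[\cite{DS}]\label{prop:DS}
There is a universal $\sigma\in(0,1/100)$ with the following property. Fix $c'>0$ and let $c'N\le n\le N$. If an $n$-particle state $\Gamma$ satisfies $\mathcal F(\Gamma)\le F_n+N^{4/5}$, then its one-particle density matrix is within $CN^{1-\sigma}$ of that of the canonical ideal gas in trace norm.
\end{proposition}

\section{Renormalized Equation of Motion}\label{sec:eom}

We have $[a_p,H]=p^2a_p+J_p$, where $J_p=\int e^{-ipx}J_x\,dx$ and $J_x=\int v(x-y)a_y^*a_ya_x\,dy$. Fix
\[
s=N^{-1/30}(N\Theta)^{-1/2},\qquad\varrho=N^{-1/30}\sqrt\Theta,\qquad L\approx s^{-1/2}\log N,\qquad I=[2s,\beta/2-2s].
\]
Since $\Theta\le CN^{2/3}$,
\begin{equation}\label{eq:param}
s\sqrt N=\varrho/\Theta,\qquad s\Theta\le N^{-1/6},\qquad L\lesssim N^{13/30},\qquad L^3\lesssim N\varrho .
\end{equation}

\subsection{Emergence of the Scattering Length}

We first treat short times. Put $D_p^t=e^{-t(p^2-\kappa)}e^{-t\cH}a_p-a_pe^{-t\cH}$ and $\Omega_t=e^{-(\beta/2-t)\cH}$.

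\begin{lemma}\label{lem:short}
For $N^{-2}\le t\le\min(N^{-1/2},\beta/8)$, $n\le N$ and all $p,q$,
\begin{gather*}
\|D_p^t\Omega_t\|_n^2+\|\Omega_tD_p^t\|_n^2+N^{-1}\|\Omega_ta_q^*D_p^t\|_n^2\lesssim Nt^2+N^{-1},\\
\sum_p\|D_p^t\Omega_t\|_n^2\lesssim Nt^2+\sqrt t .
\end{gather*}
\end{lemma}

\begin{proof}
The $D_p^t$ are the Fourier coefficients of the difference $D_x^t$ in \eqref{eq:FK} with $j=1$. Thus $|D_p^t|\preceq\int D_x^t\,dx$, and $|a_q^*|\preceq a_0^*$. Insert the upper bound from \eqref{eq:FK} into each squared norm, and normal order the operators that meet at equal times. Every $a_x$ is then at time distance at least $\beta/2$ from the next $a_y^*$. By Lemma \ref{lem:point}, each remaining annihilation operator costs a factor $N$. Listing the terms by the number of contractions, we get
\begin{align*}
\|D_p^t\Omega_t\|_n^2&\lesssim N^3\|\omega_t\|_1^2+N^2\|\omega_t\|_1^2,\\
\|\Omega_tD_p^t\|_n^2&\lesssim N^3\|\omega_t\|_1^2+N^2\|\omega_t\|_1^2+N\|\omega_t\|_2^2,\\
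\int\|D_x^t\Omega_t\|_n^2\,dx&\lesssim N^3\|\omega_t\|_1^2+N^2\|\omega_t\|_2^2 .
\end{align*}
An additional $a_0^*$ costs one more factor $N$. Now use \eqref{eq:omega} and Plancherel's theorem.
\end{proof}

In particular, $\sqrt{\gamma_p(n)}\le\|D_p^t\Omega_t\|_n+C\sqrt Ne^{-tp^2}$. Let $t_1=\min(N^{-2/3},\beta/8)$ and $K_1\approx t_1^{-1/2}\log N$, so that $K_1^3\lesssim N$. The choices $t=s$ and $t=t_1$ give
\begin{equation}\label{eq:tail}
\la\cN_{>L}\ra_n\lesssim N^{-1/15},\qquad\la\cN_{>K_1}\ra_n\lesssim N^{-1/3}.
\end{equation}

Let $\psi_x=\sum_{|k|_\infty\le L}e^{ikx}a_k$ and $C_p=\int e^{-ipx}\psi_x^*\psi_x\psi_x\,dx$.

\begin{proposition}\label{prop:ren}
For $\tau\in I$, $n\le N$ and all $p,q$,
\[
\Big\|J_p-\frac gNC_p\Big\|_{n,\tau}+N^{-1/2}\Big\|a_q^*\Big(J_p-\frac gNC_p\Big)\Big\|_{n,\tau}\lesssim\varrho .
\]
\end{proposition}

\begin{proof}
Consider products $W$ of $r$ operators $a_y^*$ followed by $r+1$ operators $a_x$, with two factors $e^{-s\cH}$ inserted anywhere. Suppose that $|A|\preceq\int W$, where the integral is over the positions, against a positive measure of mass $\mathfrak m$. Both $\tau-s$ and $\beta/2-\tau-s$ are at least $s$, and one of them is at least $\beta/8$. Since $N+s^{-3/2}\lesssim N\sqrt\Theta$, Lemma \ref{lem:point} gives
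\[
\|e^{-(\tau-s)\cH}Ae^{-(\beta/2-\tau-s)\cH}\|_n\lesssim\mathfrak m\,N^{r/2}(N\sqrt\Theta)^{(r+1)/2}.
\]
By \eqref{eq:param}, this is $\lesssim\varrho$ if $r=2$ and $\mathfrak m\lesssim s/N^2$, or if $r=1$ and $\mathfrak m\lesssim L/N^2$. Call such an $A$ negligible. It suffices to show that $e^{-s\cH}J_xe^{-s\cH}$ and $\frac gNe^{-s\cH}\psi_x^*\psi_x^2e^{-s\cH}$ both equal
\begin{equation}\label{eq:common}
\frac gN\,e^{3\kappa s}\,a^*(\sk_s^x)\,e^{-2s\cH}a(\sk_s^x)^2
\end{equation}
up to negligible terms.

In $J_x$, first move $a_ya_x$ through the right semigroup, using \eqref{eq:FK} with $j=2$. By Duhamel's formula,
\begin{equation}\label{eq:Q2}
\int(Q_s^{(2)}1)(x,y,w)\,dw\le2\int_0^s(e^{-th}1)(x-y)\,\sm(s-t)\,dt .
\end{equation}
So the error has $r=2$ and mass at most $C\int_0^s\sm(t)\sm(s-t)\,dt\le Cs/N^2$. Next move $a_y^*$ through the left semigroup, using the adjoint of \eqref{eq:FK} with $j=1$. The error has $r=2$ and mass at most $C\sm(s)\|\omega_s\|_1\le Cs/N^2$. Finally, replace $\sk_s^y$ by $\sk_s^x$ and apply \eqref{eq:scatt}. These errors have $r=1$ and mass $\lesssim N^{-2}s^{-1/2}$. We arrive at \eqref{eq:common}.

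Now write $\psi_x=a(\Pi)$, where the Dirichlet kernel $\Pi$ obeys $\|\Pi\|_1\lesssim1$ and $\|\Pi\|_\infty\le CL^3$. The same two moves give errors with $r=2$ and mass $\lesssim\|\omega_s\|_1/N$. Moreover, $\|e^{s\Delta}\Pi-\sk_s^x\|_1\le N^{-10}$ and
\[
\|(e^{-sh_2}-e^{s\Delta})\Pi\otimes\Pi\|_1\le\iint|\Pi(y)||\Pi(w)|\,\omega_s(y-w)\lesssim L/N .
\]
So we arrive at \eqref{eq:common} again.

For the second norm, keep $a_q^*$ between the two semigroups throughout. In the error terms, $|a_q^*|\preceq a_0^*$ costs a factor $\sqrt N$ by Lemma \ref{lem:point}.
\end{proof}

\subsection{The KMS Identity}

Let $A$ lower the particle number by $j\in\{0,1\}$, and let $\epsilon\in\mathbb R$. Put $\lambda=e^{-\beta(\epsilon-j\kappa)}$, and call $E=A\Omega-\lambda^{1/2}\Omega A$ the \emph{defect} of $(A,\epsilon)$. Then
\begin{equation}\label{eq:duh}
E=-\int_0^{\beta/2}e^{-\tau(\epsilon-j\kappa)}e^{-\tau\cH}\big([A,H]-\epsilon A\big)e^{-(\beta/2-\tau)\cH}\,d\tau .
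\end{equation}
The two intervals outside $I$ contribute to the integral
\begin{equation}\label{eq:ends}
D\Omega_{2s}\quad\text{and}\quad e^{-(\beta/2-2s)(\epsilon-j\kappa)}\Omega_{2s}D,\qquad\text{where } D=e^{-2s(\epsilon-j\kappa)}e^{-2s\cH}A-Ae^{-2s\cH}.
\end{equation}
If $F$ raises the particle number by $j$, cyclicity of the trace gives
\begin{equation}\label{eq:kms}
\cZ_n\la FA\ra_n-\lambda\cZ_{n-j}\la AF\ra_{n-j}=\tr_n\big(FE\Omega+\lambda^{1/2}F\Omega E\big).
\end{equation}
The right side is bounded in absolute value by
\begin{equation}\label{eq:kmserr}
\cZ_n\|E\|_n\Big(\la FF^*\ra_n^{1/2}+\big(\lambda\cZ_{n-j}\cZ_n^{-1}\la F^*F\ra_{n-j}\big)^{1/2}\Big).
\end{equation}

\subsection{High Momenta}

In this subsection $K$ is a power of two that exceeds a fixed, arbitrarily small, positive power of $N$. Put
\[
S_K=\{K/2<|k|_\infty\le K\},\qquad K_\Theta=\min(K,\sqrt\Theta),\qquad\eta_K=K^{-1/2}+N^{-1/30}.
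\]
For $k\in S_K$, let $E_k$ be the defect of $(a_k,k^2)$ and let $\lambda_k=e^{-\beta(k^2-\kappa)}\le e^{-\beta K^2/8}$. Iterating \eqref{eq:kms} gives
\begin{equation}\label{eq:ibp}
\la Fa_k\ra_n=\sum_{m\ge1}\lambda_k^m\frac{\cZ_{n-m}}{\cZ_n}\la[a_k,F]\ra_{n-m}+\frac1{\cZ_n}\sum_{m\ge0}\lambda_k^m\tr_{n-m}\big(FE_k\Omega+\lambda_k^{1/2}F\Omega E_k\big).
\end{equation}
We call the second sum the remainder. For a family $(F_k)_{k\in S_K}$, the absolute values of the remainders add up to at most
\begin{equation}\label{eq:rem}
\begin{gathered}
C\cV_K\max_{n\le N}\Big(\sum_{k\in S_K}\la F_kF_k^*+\lambda_kF_k^*F_k\ra_n\Big)^{1/2},\\
\text{where}\quad\cV_K=\Big(1+\frac T{K^2}\Big)\max_{n\le N}\Big(\sum_{k\in S_K}\|E_k\|_n^2\Big)^{1/2}.
\end{gathered}
\end{equation}
For $F=a_k^*$, the first sum in \eqref{eq:ibp} is
\[
\widehat\gamma_k(n)=\sum_{m=1}^ne^{-m\beta k^2}Z_{n-m}/Z_n\le\lambda_k/(1-\lambda_k).
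\]

The operator $C_p$ is the sum of $a_{k_1}^*a_{k_2}a_{k_3}$ over $k_2+k_3-k_1=p$ with $|k_i|_\infty\le L$. The terms with $k_1\in\{k_2,k_3\}$ are called resonant. They occur only for $|p|_\infty\le L$, and add up to
\begin{equation}\label{eq:res}
(2\cN-2\cN_{>L}-\cN_p)a_p .
\end{equation}
Let $C_{p,K}$ be the sum of the non-resonant terms with $K/2<\max_i|k_i|_\infty\le K$.

\begin{proposition}\label{prop:high}
The following holds uniformly in $n\le N$.
\begin{enumerate}[a)]
\item $\cV_K\lesssim\eta_K(\Theta/K_\Theta)^{1/2}$, $\ \sum_{k\in S_K}\gamma_k(n)\lesssim\Theta K_\Theta$, and $\sum_{|k|_\infty>K}|\gamma_k(n)-\widehat\gamma_k(n)|\lesssim\eta_K\Theta$.
\item If $4|p|_\infty\le K\le L$, then $\la C_{p,K}^*C_{p,K}+C_{p,K}C_{p,K}^*\ra_n\lesssim N^2\Theta\,(K^{-1}+N^{-1/30})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j_K$ be the supremum of $\|J_p\|_{n,\tau}$ over $|p|_\infty>K/2$, $\tau\in I$ and $n\le N$. By Proposition \ref{prop:ren}, $j_K\le N^C$. We derive an inequality for $j_K$ that improves under iteration.

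\emph{Step 1. Defects.} By \eqref{eq:duh}, \eqref{eq:ends} and Lemma \ref{lem:short} with $t=2s$, we have for $k\in S_K$
\[
\|E_k\|_n\lesssim\frac{j_K}{T+K^2}+e^{-\beta K^2/32}\frac\varrho\Theta+\|D_k^{2s}\Omega_{2s}\|_n .
\]
The last term is $\lesssim\varrho/\Theta$, which we use if $K^2\le T$. Its $\ell^2$ norm in $k$ is $\lesssim N^{-1/30}$, which we use if $K^2>T$. For $K>K_1$ we can instead use $\|E_k\|_n\le\sqrt{\gamma_k(n)}+\sqrt{N\lambda_k}$ and \eqref{eq:tail}. Therefore
\begin{equation}\label{eq:V}
\cV_K\lesssim K^{-1/2}(j_K+\varrho)+N^{-1/30},\qquad\qquad\cV_K\lesssim N^{-1/6}\quad\text{if }K>K_1 .
\end{equation}

\emph{Step 2. Occupation numbers.} For any $S\subset S_K$, \eqref{eq:rem} gives
\begin{equation}\label{eq:occ}
\sum_{k\in S}|\gamma_k(n)-\widehat\gamma_k(n)|\le C\cV_K\max_{n'\le N}\Big(\sum_{k\in S}\big(\gamma_k(n')+\lambda_k\big)\Big)^{1/2}.
\end{equation}
Since $\sum_{S_K}\lambda_k/(1-\lambda_k)\le C\Theta K_\Theta$, it follows that
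\begin{equation}\label{eq:occ2}
\gamma_k(n)\le C(T/K^2+\cV_K^2)\quad(k\in S_K),\qquad\sum_{k\in S_K}\gamma_k(n)\le C(\Theta K_\Theta+\cV_K^2).
\end{equation}

\emph{Step 3. Non-resonant terms.} Let $\mu_n$ be the Husimi measure of $\la\cdot\ra_n$ for the modes $|k|_\infty\le L$. It is the probability measure with $\mu_n(P)=\la P^{\rm aW}\ra_n$ for polynomials $P(u,\bar u)$. Here $P^{\rm aW}$ is obtained by substituting $a_k,a_k^*$ for $u_k,\bar u_k$, with the annihilation operators on the left. We use the standard facts
\[
a_kP^{\rm aW}=(u_kP)^{\rm aW},\qquad[a_k,P^{\rm aW}]=(\partial_{\bar u_k}P)^{\rm aW},\qquad\la(P^{\rm aW})^*P^{\rm aW}\ra_n\le\mu_n(|P|^2).
\]
Let $u^K(x)=\sum_{|k|_\infty\le K}u_ke^{ikx}$, and let $U_K$ be the maximum of $\|u^{K'}\|_\infty^2$ over dyadic $K'\le K$. Normal ordering and Lemma \ref{lem:point} give $\mu_n(|u^K(x)|^{2r})\lesssim(N+K^3)^r$ for each $r$. Bernstein's inequality $\|u^K\|_\infty\le CK^{3/(2r)}\|u^K\|_{2r}$, with $r$ large, then yields
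\begin{equation}\label{eq:U}
\mu_n(U_K^r)\lesssim(N+K^3)^r\qquad\text{for each fixed }r .
\end{equation}

The factors of a non-resonant monomial commute. So $C_{p,K}$ is the anti-Wick quantization of the corresponding sum of $\bar u_{k_1}u_{k_2}u_{k_3}$. Split this sum into three parts, according to the first $i$ with $k_i\in S_K$. Each part, after complex conjugation if $i=1$, has the form
\[
Y=\sum_{k\in S_K}u_kY_k,\qquad\partial_{\bar u_k}Y_k=0,
\]
where the last property comes from non-resonance. Each of $Y_k$ and $\partial_{u_k}Y$ is a sum of at most two Fourier coefficients, at momenta $\pm(p\pm k)$, and possibly a term $O(|u_ku_p|)$. The Fourier coefficients are those of products of two of the fields $u^K$, $u^{K/2}$, $u^K-u^{K/2}$ and their conjugates. By Plancherel,
\[
\Xi:=\sum_{k\in S_K}\big(|Y_k|^2+|\partial_{u_k}Y|^2\big)\le CU_K^2,\qquad|Y|\le CU_K^{3/2}.
\]

Let $F_k=(Y_k\bar Y)^{\rm aW}$. Then $\mu_n(|Y|^2)=\sum_k\la a_kF_k\ra_n$, and $[a_k,F_k]$ has the symbol $Y_k\overline{\partial_{u_k}Y}$. Put $y^2=\max_{n\le N}\mu_n(|Y|^2)$. From \eqref{eq:ibp} and \eqref{eq:rem},
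\[
y^2\le C(1+T/K^2)\max_n\mu_n(\Xi)+C\cV_K\max_n\mu_n(|Y|^2\Xi)^{1/2}.
\]
By \eqref{eq:U}, the event $U_K>N^\varepsilon(N+K^3)$ has probability smaller than any power of $N$. So the last maximum is $\lesssim(N+K^3)(y+1)$, and we obtain
\begin{equation}\label{eq:y}
y\lesssim1+\Big((1+T/K^2)\max_n\mu_n(\Xi)\Big)^{1/2}+(N+K^3)\cV_K .
\end{equation}
Summed over the three parts, this bounds $\la C_{p,K}^*C_{p,K}+C_{p,K}C_{p,K}^*\ra_n^{1/2}$. By \eqref{eq:logconv} it also bounds $\|C_{p,K}\|_{n,\tau}$.

\emph{Step 4. Conclusion.} Insert $\mu_n(\Xi)\lesssim(N+K^3)^2$ and \eqref{eq:V} into \eqref{eq:y}. Recall that $K^3\lesssim N$ for $K\le K_1$, and $K^3\lesssim N\varrho$ for $K\le L$. For all $p$ we get
\[
N^{-1}\|C_{p,K}\|_{n,\tau}\lesssim1+\varrho+\sqrt T/K+K^{-1/2}j_K .
\]
If $|p|_\infty>K/2$, only the $C_{p,K'}$ with $K/4\le K'\le L$ are non-zero. The resonant part \eqref{eq:res} is controlled by \eqref{eq:logconv} and \eqref{eq:occ2}. Proposition \ref{prop:ren} now gives
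\[
j_K\lesssim1+\varrho+\sqrt T/K+K^{-1/2}j_{K/4}.
\]
A bounded number of iterations yields $j_K\lesssim1+\varrho+\sqrt T/K$. With \eqref{eq:V} and \eqref{eq:occ2}, this proves the first two bounds in a). The third follows from \eqref{eq:occ} for the shells up to $K_1$, and from \eqref{eq:tail} beyond.

In b), the momenta $p\pm k$ satisfy $|p\pm k|_\infty>K/4$. So one of the two fields in each product carries a momentum larger than $K/8$, and $\Xi\le CU_K\sum_{K/8<|k|_\infty\le K}|u_k|^2$. Since $\mu_n(|u_k|^2)=\gamma_k(n)+1$, part a) and \eqref{eq:U} give
\[
\mu_n(\Xi)\lesssim(N+K^3)(\Theta K_\Theta+K^3).
\]
Thus $N^{-2}(1+T/K^2)\mu_n(\Xi)$ is $\lesssim\Theta^2/N$ if $K^2\le\Theta$, and $\lesssim\varrho+\varrho^2$ otherwise. Both bounds are $\lesssim N^{-1/30}\Theta$. Also $(1+K^3/N)\cV_K\lesssim\eta_K\sqrt\Theta$, by a) and \eqref{eq:V}. Now b) follows from \eqref{eq:y}.
\end{proof}

\subsection{Low Momenta}

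Fix $\eta=N^{-\sigma/400}$ and $K_0\approx\eta^{-28}$. We distinguish two regimes:
\[
\text{(I)}\quad N_0\ge\eta N,\qquad\qquad\text{(II)}\quad N_0<\eta N .
\]
In (II) we have $T\sim N^{2/3}$, because $N-N_0\le CT^{3/2}$. In this subsection, $N/2\le n\le N$ in regime (I) and $0\le n\le N$ in regime (II). Put
\[
\Theta_n=\Theta+\max_{q\ne0}\gamma_q(n),\qquad\theta_m=\sum_{p\in\Lambda^*}e^{-m\beta p^2}.
\]

\begin{lemma}\label{lem:tilt}
For $|p|_\infty\le K_0$ and $q\ne0$,
\begin{align*}
\la\cN_q(\cN_p+1)\ra_n&\le CN^{1-\sigma}(\gamma_p(n)+\Theta),\\
\la(\cN_0-N_0(n))^2(\cN_p+1)\ra_n&\le CN^{2-\sigma}(\gamma_p(n)+\Theta).
\end{align*}
\end{lemma}

\begin{proof}
First let $n\le\theta_1/4$ in regime (II), where $\theta_1\sim N$. Proposition \ref{prop:high} a) gives $n\ge(\theta_1-CK_0^3)Z_{n-1}/Z_n-\Theta$, so $Z_{n-1}/Z_n\le1/2$. By \eqref{eq:zero} and induction, $\gamma_p(n)\le1$ for all $p$. Both claims follow since $\Theta\ge N^\sigma$.

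We may now assume $n\ge c'N$. Let $A=a_{p_1}\cdots a_{p_r}$, with $r\le2$ and $|p_i|_\infty\le K_0$, and let $M=\la A^*A\ra_n$. We claim that for all $k$,
\begin{equation}\label{eq:tilt}
|\la A^*(\cN_k-\delta_{k0}N_0(n))A\ra_n|\le CN^{1-\sigma}(M+N^{r-1}).
\end{equation}
The lemma follows by taking $A=1$, $a_0$, $a_p$ and $a_0a_p$.

For $r=0$, \eqref{eq:tilt} follows from Proposition \ref{prop:DS}, and it is trivial if $M\le N^{r-1-\sigma}$. Otherwise, let $\Gamma$ be the $n$-particle Gibbs state. The states $\Gamma'=A\Gamma A^*/M$ and $\Gamma''=\Gamma^{1/2}A^*A\Gamma^{1/2}/M$ have the same entropy. Since $\Gamma''\le N^r\Gamma/M$, operator monotonicity of the logarithm gives $\mathcal F(\Gamma'')\le F_n+T\log(N^r/M)$. Together with Proposition \ref{prop:mu},
\[
\mathcal F(\Gamma')\le F_{n-r}+2\kappa+CT\log N+M^{-1}|\la A^*[A,H]\ra_n| .
\]
By translation invariance, $\|a_yA\|_{n,0}^2\le NM$. By \eqref{eq:FK} and Lemma \ref{lem:point}, $\|a_xa_y\|_{n,0}\lesssim N(e^{-th}1)(x-y)$ with $t=N^{-2}$. Hence $\iint v(x-y)\|a_xa_y\|_{n,0}\lesssim1$. For $r=2$,
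\[
[A,H]=(p_1^2+p_2^2)A+J_{p_1}a_{p_2}+J_{p_2}a_{p_1}+\iint v(x-y)e^{-ip_1x-ip_2y}a_xa_y .
\]
For $r=1$ and $r=2$, Cauchy--Schwarz therefore gives $|\la A^*[A,H]\ra_n|\lesssim K_0^2M+\sqrt{N^rM}$. It follows that $\mathcal F(\Gamma')\le F_{n-r}+N^{4/5}$. Proposition \ref{prop:DS}, applied to $\Gamma'$, yields \eqref{eq:tilt}.
\end{proof}

Define
\[
\cL_p=\frac gN\big(2\cN a_p+a_{-p}^*a_0^2\big)\quad(p\ne0),\qquad\cL_0=\frac gN(2\cN-\cN_0)a_0 .
\]

\begin{proposition}\label{prop:low}
Let $|p|_\infty,|q|_\infty\le K_0/4$ and $\tau\in I$. Then
\[
\|a_q^*(J_p-\cL_p)\|_{n,\tau}\lesssim\eta^{14}\sqrt{N\Theta_n}.
\]
In regime (II) we also have $\|J_p-\cL_p\|_{n,\tau}\lesssim\eta^{14}\sqrt{\Theta_n+\Theta_{n-1}}$ for $n\geq1$.
\end{proposition}

\begin{proof}
Let $R_p=\frac gNC_p-\cL_p$. We claim that
\begin{equation}\label{eq:R}
\la R_p^*R_p+R_pR_p^*\ra_n\lesssim\eta^{28}\Theta_n .
\end{equation}
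By \eqref{eq:res}, $\frac NgR_p$ consists of three kinds of terms. The first is $-2\cN_{>L}a_p$, which is controlled by \eqref{eq:tail}. The second are the $C_{p,K}$ with $K_0<K\le L$, which are controlled by Proposition \ref{prop:high} b). The third are $O(K_0^6)$ cubic monomials $A$ with momenta $|k_i|_\infty\le K_0$, at least two of them non-zero. For these, Lemma \ref{lem:tilt} gives
\[
\la A^*A+AA^*\ra_n\le C\Big\la\prod_i(\cN_{k_i}+1)\Big\ra_n\le CN^{2-\sigma}\Theta_n .
\]
As $K_0^{12}N^{-\sigma}\le\eta^{28}$, \eqref{eq:R} follows.

The commutator $[a_q,R_p^*]$ is bounded by a constant on $\{\cN\le N\}$. So both assertions follow from \eqref{eq:R}, \eqref{eq:logconv} and Proposition \ref{prop:ren}.
\end{proof}

\section{One-body density matrix}\label{sec:one}

\subsection{The Condensed Regime}

Assume (I), let $N-N^{3/4}\le n\le N$, and let $K\approx\eta^{-4}$. Since $|N_0(n)-N_0|\le N^{3/4}$, Lemma \ref{lem:tilt} holds with $N_0$ in place of $N_0(n)$. We prove
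\begin{equation}\label{eq:I}
\sum_{p\ne0}|\gamma_p(n)-\gamma_p^{\rm gc}-b_p|\lesssim\eta\Theta .
\end{equation}

\emph{Momenta $0<|p|_\infty\le K$.} As in \cite{Sei}, we use the number conserving operators $B_p=a_0^*a_p$. They satisfy $\|B_p\|_{n,\tau}^2\le CN\Theta_n$ and
\[
[B_p,H]=p^2B_p+a_0^*J_p-(a_p^*J_0)^*,\qquad a_0^*\cL_p-(a_p^*\cL_0)^*=\frac gN\big((\cN_0-1)B_p+\cN_0B_{-p}^*\big).
\]
By Proposition \ref{prop:low} and Lemma \ref{lem:tilt}, for $\tau\in I$,
\[
\big\|[B_p,H]-(p^2+g\xi)B_p-g\xi B_{-p}^*\big\|_{n,\tau}\lesssim\eta^{14}\sqrt{N\Theta_n}.
\]
Let $\tanh2\nu_p=g\xi/(p^2+g\xi)$ and $c_p=\cosh(\nu_p)B_p+\sinh(\nu_p)B_{-p}^*$. Then $[c_p,H]-\epsilon_pc_p$ obeys the same bound. For the end terms \eqref{eq:ends}, we use
\[
e^{-tp^2}e^{-t\cH}B_p-B_pe^{-t\cH}=a_0^*D_p^t-e^{-tp^2}(a_p^*D_0^t)^*
\]
and its adjoint, with $t=2s$. By Lemma \ref{lem:short}, these terms have norm $\lesssim\sqrt N\varrho/\Theta+sK^2\sqrt{N\Theta_n}$. Since $\int_Ie^{-\tau\epsilon_p}d\tau\le C/\Theta$, the defect of $(c_p,\epsilon_p)$ satisfies $\|E\|_n\lesssim\eta^{14}\sqrt{N\Theta_n}/\Theta$. For $F=c_p^*$ and $F=c_{-p}$, \eqref{eq:kms} and \eqref{eq:kmserr} give
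\[
\la Fc_p\ra_n=\frac{\la[c_p,F]\ra_n}{e^{\beta\epsilon_p}-1}+\tO(\eta^{14}N\Theta_n).
\]
We have $[B_p,B_p^*]=\cN_0-\cN_p$ and $[B_p,B_{-p}]=0$. So $\la[c_p,c_{-p}]\ra_n=0$, and $\la[c_p,c_p^*]\ra_n=N_0+O(N^{1-\sigma})$ by Proposition \ref{prop:DS}. Using $B_p=\cosh(\nu_p)c_p-\sinh(\nu_p)c_{-p}^*$, we find
\begin{equation}\label{eq:pair}
\begin{split}
\la(\cN_0+1)\cN_p\ra_n&=N_0(\gamma_p^{\rm gc}+b_p)+\tO(\eta^{14}N\Theta_n),\\
\la a_0^{*2}a_pa_{-p}\ra_n&=N_0\alpha_p+\tO(\eta^{14}N\Theta_n).
\end{split}
\end{equation}
Lemma \ref{lem:tilt}, Proposition \ref{prop:DS} and Cauchy--Schwarz show that
\begin{equation}\label{eq:cov}
|\la\cN_0\cN_p\ra_n-N_0\gamma_p(n)|+|\la\cN_0\cN_p\ra_n-\gamma_0(n)\gamma_p(n)|\le CN^{1-\sigma/2}\Theta_n .
\end{equation}
This bound holds in regime (II) as well. As $N_0\ge\eta N$, we get $|\gamma_p(n)-\gamma_p^{\rm gc}-b_p|\lesssim\eta^{13}\Theta_n$. For $|p|_\infty>K$, Proposition \ref{prop:high} a) gives $\gamma_p(n)\le C\Theta$. It follows that $\Theta_n\le C\Theta$, and that the momenta $|p|_\infty\le K$ contribute $\tO(\eta\Theta)$ to \eqref{eq:I}.

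\emph{Momenta $|k|_\infty>K$.} The $b_k$ are negligible here, by \eqref{eq:bsize}. Since $\widehat\gamma_k(n)\le\gamma_k^{\rm gc}+C\kappa T|k|^{-4}$, Proposition \ref{prop:high} a) gives
\begin{equation}\label{eq:upper}
\sum_{|k|_\infty>K}\big(\gamma_k(n)-\gamma_k^{\rm gc}\big)_+\lesssim\eta^2\Theta .
\end{equation}
It remains to bound $\la\cN_{>K}\ra_n$ from below. Iterating \eqref{eq:zero} and using Proposition \ref{prop:mu}, we get
\[
Z_{n-m}\gamma_0(n-m)\ge Z_n\big(\gamma_0(n)-me^{m\beta\kappa}\big).
\]
Insert this into \eqref{eq:ibp} with $F=\cN_0a_k^*$, and sum over $K<|k|_\infty\le K_1$. We have $\sum_k\sum_mm\lambda_k^m\le CT^2$, and the remainders are $\tO(\eta^2N\Theta)$ by \eqref{eq:rem} and Proposition \ref{prop:high} a). Hence
\[
\la\cN_0\cN_{>K}\ra_n\ge\gamma_0(n)\sum_{|k|_\infty>K}\gamma_k^{\rm gc}-\tO(\eta^2N\Theta).
\]
On the other hand, $\cN_0+\cN_+=n$ implies $\la\cN_0\cN_+\ra_n\le\gamma_0(n)\la\cN_+\ra_n$. By \eqref{eq:cov},
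\[
\la\cN_0\cN_{>K}\ra_n\le\gamma_0(n)\la\cN_{>K}\ra_n+CK^3N^{1-\sigma/2}\Theta .
\]
Dividing by $\gamma_0(n)\ge\eta N/2$ gives $\sum_{|k|_\infty>K}(\gamma_k(n)-\gamma_k^{\rm gc})\ge-\tO(\eta\Theta)$. Together with \eqref{eq:upper}, this proves \eqref{eq:I}.

Finally, \eqref{eq:ideal} and $N_0(N-m)\le N_0$ give $N_0\le m+N_0Z^\id_{N-m}/Z^\id_N$. Therefore
\[
0\le\sum_{p\ne0}(\gamma_p^{\rm gc}-\gamma_p^\id)\le\frac1{N_0}\sum_{p\ne0}\sum_{m\geq1}me^{-m\beta p^2}\le\frac{CT^2}{N_0}\le\eta\Theta ,
\]
and each summand on the left is non-negative. The mode $p=0$ is fixed by the trace. This proves \eqref{eq:main1} in regime (I).

\subsection{The Critical and the Normal Regime}

In regime (II) the condensate need not be concentrated, and the operators $B_p$ are of no use. We show instead that the $\gamma_p(n)$ nearly satisfy the recursion in $n$ behind \eqref{eq:ideal}. The next lemma says that this recursion is stable, even at the critical point. Its proof uses the hazard rate order from probability theory.

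\begin{lemma}\label{lem:comp}
Let $w_0,\dots,w_n>0$ and $\ell\in\mathbb N$. Put
\[
\widetilde\gamma_p(j)=\sum_{m=1}^je^{-m\beta p^2}w_{j-m}/w_j,\qquad M_j=\sum_p\widetilde\gamma_p(j).
\]
If $|M_j-j|\le\ell$ for all $j\le n$, then $\sum_p|\widetilde\gamma_p(n)-\gamma_p^\id(n)|\le C\ell(1+\log\theta_1)$.
\end{lemma}

\begin{proof}
We may assume $n>2\ell$. Let $\pi_j(m)=\theta_mw_{j-m}/(M_jw_j)$. This is the law of a random variable $S\in\{1,\dots,j\}$. Its hazard rate is $\sh_j(m)=\pi_j(m)/\pi_j(S\ge m)$. For two such laws, write $\pi\le\pi'$ if $\sh\ge\sh'$ on the support of $\pi$, and this support is contained in that of $\pi'$. Since
\[
\pi(S>m'\mid S\ge m)=\prod_{i=m}^{m'}(1-\sh(i)),
\]
the laws conditioned on $S\ge m$ are then stochastically ordered, for every $m$.

By Cauchy--Schwarz, $q_m=\theta_{m+1}/\theta_m$ increases with $m$. From the definitions,
\[
\frac1{\sh_{j+1}(1)}=1+\frac{M_j}{\theta_1}\,\mathbb E_{\pi_j}[q_S],\qquad\frac1{\sh_{j+1}(m+1)}=\frac{\mathbb E_{\pi_j}[q_S\mid S\ge m]}{q_m\,\sh_j(m)} .
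\]
So $\pi_{j+1}$ is an increasing function of $\pi_j$ and $M_j$. The ideal gas corresponds to $w_j=Z_j^\id$ and $M_j=j$, and $\pi_1=\pi_1^\id$ is the least element of the order. By induction,
\[
\pi^\id_{n-\ell}\le\pi_n\le\pi^\id_{n+\ell}.
\]
Since $j\pi_j^\id(m)$ increases with $j$, we have $\|\pi^\id_{n\pm\ell}-\pi_n^\id\|_1\le2\ell/n$. Hence the distribution functions of $\pi_n$ and $\pi_n^\id$ differ by at most $2\ell/n$.

Now $\widetilde\gamma_p(n)=M_n\sum_m\pi_n(m)\phi_m(p)$, where $\phi_m(p)=e^{-m\beta p^2}/\theta_m$ is a probability on $\Lambda^*$. From $\phi_m\ge q_m\phi_{m+1}$ we get
\[
\sum_m\|\phi_{m+1}-\phi_m\|_1\le2\sum_m(1-q_m)\le2\log\theta_1 .
\]
A summation by parts finishes the proof.
\end{proof}

Assume (II), and let $K\approx\eta^{-1/4}$. Put $\bar\Theta_n=\max_{j\le n}\Theta_j$, $\Sigma_n=2g(n-1)/N$ and $z_n=e^{-\beta\Sigma_n}Z_{n-1}/Z_n\le3/2$. Let $|p|_\infty\le K$. Since $N_0(n)\le\eta N$, Lemma \ref{lem:tilt} gives
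\begin{equation}\label{eq:small}
\la\cN_0^2(\cN_p+1)\ra_n\le C\eta^2N^2(\gamma_p(n)+\Theta).
\end{equation}
By \eqref{eq:logconv}, this controls $\cL_p-\Sigma_na_p$ on the $n$-particle sector. Together with Proposition \ref{prop:low} and Lemma \ref{lem:short}, it shows that the defect of $(a_p,p^2+\Sigma_n)$ satisfies
\[
\|E\|_n\le C\beta\eta\big(\bar\Theta_n+\gamma_p(n)+z_n\gamma_p(n-1)\big)^{1/2}.
\]
Apply \eqref{eq:kms} and \eqref{eq:kmserr} with $F=a_p^*$. The error term containing $z_n\gamma_p(n-1)$ can be absorbed, because $\beta p^2\le1$ and $\beta\eta$ is small. We obtain
\[
\big|\gamma_p(n)-z_ne^{-\beta p^2}(\gamma_p(n-1)+1)\big|\le C\beta\eta\big(\bar\Theta_n+\gamma_p(n)\big).
\]
Define $\zeta_n=\gamma_0(n)/(\gamma_0(n-1)+1)$ if $\gamma_0(n)\ge\bar\Theta_n$, and $\zeta_n=z_n$ otherwise. Then $\zeta_n=z_n(1+O(\beta\eta))\le2$, and
\[
\gamma_p(n)=\zeta_ne^{-\beta p^2}(\gamma_p(n-1)+1)+r_p(n),\qquad|r_p(n)|\le C\beta\eta\bar\Theta_n ,
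\]
with $r_0(n)=0$ whenever $\gamma_0(n)\ge\bar\Theta_n$. Define $\widetilde\gamma_p$ and $M_n$ as in Lemma \ref{lem:comp}, with $w_n=(\zeta_1\cdots\zeta_n)^{-1}$. Then $\widetilde\gamma_p$ solves the same recursion without $r_p$. So for $|p|_\infty\le K$,
\begin{equation}\label{eq:diff}
|\gamma_p(n)-\widetilde\gamma_p(n)|\le\sum_{j\le n}e^{-(n-j)\beta p^2}\frac{w_j}{w_n}|r_p(j)|\le C\beta\eta\bar\Theta_n\big(1+\widetilde\gamma_p(n)\big).
\end{equation}
For $|k|_\infty>K$ we have $|\widetilde\gamma_k(n)-\widehat\gamma_k(n)|\le CT|k|^{-4}$, since $w_{n-m}/w_n=e^{O(m\beta)}Z_{n-m}/Z_n$. By Proposition \ref{prop:high} a),
\begin{equation}\label{eq:diffhigh}
\sum_{|k|_\infty>K}|\gamma_k(n)-\widetilde\gamma_k(n)|\lesssim\eta^{1/8}T .
\end{equation}

Let $\ell=\lceil\eta^{1/10}T\rceil$. We show by induction on $n\le N$ that
\begin{equation}\label{eq:ind}
\sum_p|\gamma_p(n)-\widetilde\gamma_p(n)|\le\ell .
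\end{equation}
Suppose this holds for all $j<n$. Then $|M_j-j|\le\ell$ for these $j$, and Lemma \ref{lem:comp} gives
\begin{equation}\label{eq:prev}
\sum_p|\widetilde\gamma_p(j)-\gamma_p^\id(j)|\le T/2\qquad(j<n).
\end{equation}
As $\zeta_n\le2$, we get $\widetilde\gamma_p(j)\le3T$ for $p\ne0$ and $j\le n$. Then \eqref{eq:diff} and \eqref{eq:diffhigh} give $\bar\Theta_n\le CT+C\eta\bar\Theta_n$, that is, $\bar\Theta_n\le CT$. So the modes $p\ne0$ contribute $CK^3\eta T+\tO(\eta^{1/8}T)$ to \eqref{eq:ind}.

For $p=0$, let $n'$ be the last index $j\le n$ with $r_0(j)\ne0$; if there is none, the error vanishes. We have $\gamma_0(n')\le CT$, hence $\widetilde\gamma_0(n')\le CT$ by \eqref{eq:diff}. Put $W_j=w_0+\dots+w_j=w_j(1+\widetilde\gamma_0(j))$. The first bound in \eqref{eq:diff} gives
\[
|\gamma_0(n)-\widetilde\gamma_0(n)|\le C\eta\big(1+\widetilde\gamma_0(n)\big)W_{n'}/W_n .
\]
This is at most $C\eta T$ if $n'=n$. If $n'<n$, then \eqref{eq:prev} yields $\widetilde\gamma_0(j)\le C'T+j-n'$ for $n'\le j<n$. It follows that
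\[
\frac{W_n}{W_{n'}}\ge\prod_{n'<j<n}\Big(1+\frac1{\widetilde\gamma_0(j)}\Big)\ge\frac{C'T+n-n'}{C'T+1},\qquad1+\widetilde\gamma_0(n)\le3(C'T+n-n').
\]
So the error is again at most $C\eta T$. No constant depends on $n$, and \eqref{eq:ind} follows for large $N$.

Combining \eqref{eq:ind} with Lemma \ref{lem:comp}, we conclude that
\begin{equation}\label{eq:II}
\sum_p|\gamma_p(n)-\gamma_p^\id(n)|\lesssim\eta^{1/10}T\qquad(n\le N).
\end{equation}
Since $\sum_p|b_p|\le C\eta\Theta$ by \eqref{eq:bsize}, this proves \eqref{eq:main1} in regime (II).

\section{Two-body density matrix}\label{sec:two}

In both regimes, \eqref{eq:I} and \eqref{eq:II} show that for $N-N^{3/4}\le n\le N$ and $K\geq1$,
\begin{equation}\label{eq:input}
\begin{gathered}
\sum_p|\gamma_p(n)-\gamma_p|\lesssim N-n+\eta^{1/10}\Theta,\\
\sum_{0<|p|_\infty\le K}\gamma_p(n)\le C\Theta K_\Theta,\qquad\sum_{p\ne0}\gamma_p(n)^2\le C\Theta^2 .
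\end{gathered}
\end{equation}
Let $\mathcal W=\gamma^{(2)}-(1+\mathrm{Ex})\gamma^{(1)}\otimes\gamma^{(1)}$. Its matrix elements are
\[
\mathcal W(k,l;k',l')=\la a_{k'}^*a_{l'}^*a_la_k\ra_N-(\delta_{kk'}\delta_{ll'}+\delta_{kl'}\delta_{lk'})\gamma_k\gamma_l ,
\]
and they vanish unless $k+l=k'+l'$. Let $P_K$ project onto $|k|_\infty,|l|_\infty\le K$; in particular, $P_0$ projects onto $\ph_0\otimes\ph_0$. Let $K_2\approx\eta^{-1/20}$. We split $\mathcal W$ according to the largest of its four momenta.

\emph{Largest momentum above $K_1$.} Positivity of $\gamma^{(2)}$ and \eqref{eq:tail} give
\[
\tr|(1-P_{K_1})\gamma^{(2)}(1-P_0)|\le2N\big(\la\cN_{>K_1}\ra_N\la\cN_+\ra_N\big)^{1/2}\lesssim N^{5/6}\Theta .
\]
The operator $(1-P_{K_1})\gamma^{(2)}P_0$ has rank one, with entries $|\la a_0^{*2}a_{-k}a_k\ra_N|\le N\sqrt{\gamma_k(\gamma_k+1)}$. So its trace norm is $\lesssim N^{5/6}$. The product term contributes $\lesssim N^{2/3}$. Thus $\tr|\mathcal W-P_{K_1}\mathcal WP_{K_1}|\lesssim N^{5/6}\Theta$.

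\emph{Largest momentum in $S_K$, with $K_2<K\le K_1$.} Since $\mathcal W=\mathcal W^*=\mathrm{Ex}\,\mathcal W$, it suffices to treat the block with $k\in S_K$ and $|l|_\infty,|k'|_\infty,|l'|_\infty\le K$. Apply \eqref{eq:ibp} with $F=a_{k'}^*a_{l'}^*a_l$. The terms with $m\ge N^{3/4}-1$ are smaller than any power of $N$, and we drop them. The first sum in \eqref{eq:ibp} is
\[
(\delta_{kk'}\delta_{ll'}+\delta_{kl'}\delta_{lk'})\sum_{m\ge1}\lambda_k^m\frac{\cZ_{N-m}}{\cZ_N}\gamma_l(N-m).
\]
By Proposition \ref{prop:high} a) and \eqref{eq:input}, it differs from the product term in trace norm by
\[
\lesssim N\eta_K\Theta+\sum_{k\in S_K}\sum_{m\geq1}\lambda_k^m(m+\eta^{1/10}\Theta)\lesssim(\eta_K+\eta^{1/10})N\Theta .
\]

We turn to the remainder. In the column $(k',l')=(0,0)$ we have $l=-k$. By \eqref{eq:kmserr}, this column has $\ell^2$ norm at most $CN\sqrt\Theta\,\cV_K$. For the other columns we use that a matrix $(\la\Phi_j,\Psi_i\ra)_{ij}$ has trace norm at most $(\sum_j\|\Phi_j\|^2)^{1/2}(\sum_i\|\Psi_i\|^2)^{1/2}$. Put $n=N-m$ and $\fe^2=\sum_{k\in S_K}\|E_k\|_n^2$. With the Hilbert--Schmidt inner product,
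\begin{align*}
\tr_n(FE_k\Omega)&=\la a_{l'}a_{k'}\Omega,\,a_lE_k\ra,\\
\tr_n(F\Omega E_k)&=\la a_l^*E_k^*,\,a_{k'}^*a_{l'}^*\Omega\ra-(\delta_{kk'}\delta_{ll'}+\delta_{kl'}\delta_{lk'})\tr_n(a_k^*\Omega E_k).
\end{align*}
One of $k',l'$ is non-zero. So by \eqref{eq:input}, these two matrices have trace norms at most
\[
C\cZ_n\,\fe\,N(\Theta K_\Theta)^{1/2}\qquad\text{and}\qquad C\cZ_n\,\fe\,(N+K^3)(\Theta K_\Theta+K^3)^{1/2}.
\]
The second matrix comes with the factor $\lambda_k^{1/2}\le e^{-\beta K^2/16}$, which reduces its bound to the first one. After summation over $m$, the remainder has trace norm
\[
\lesssim N(\Theta K_\Theta)^{1/2}\cV_K\lesssim\eta_KN\Theta .
\]
All these shells together contribute $\tO(\eta^{1/40}N\Theta)$. By \eqref{eq:bsize}, the part $|p|_\infty>K_2$ of the pairing term in \eqref{eq:main2} obeys the same bound.

\emph{All momenta at most $K_2$.} There are $O(K_2^{12})$ entries, and we estimate them one by one. If at least three momenta are non-zero, then
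\[
|\la a_{k'}^*a_{l'}^*a_la_k\ra_N|\le\big(\la\cN_{k'}\cN_{l'}\ra_N\la\cN_k\cN_l\ra_N\big)^{1/2}\le CN^{1-\sigma/2}\Theta
\]
by Lemma \ref{lem:tilt}, and the product term is $O(\Theta^2)$. The entries $\mathcal W(0,p;0,p)$, $p\neq0$, and their exchanges are $O(N^{1-\sigma/2}\Theta)$ by \eqref{eq:cov}. Moreover,
\[
\mathcal W(p,-p;0,0)=N_0\alpha_p+O(\eta N\Theta).
\]
In regime (I) this follows from \eqref{eq:pair}. In regime (II), both $\mathcal W(p,-p;0,0)$ and $N_0\alpha_p$ are $O(\eta N\Theta)$, by \eqref{eq:small} and \eqref{eq:bsize}. Leaving aside the entry $(0,0;0,0)$, the total error is $O(K_2^{12}\eta N\Theta)=O(\eta^{2/5}N\Theta)$.

\emph{Conclusion.} Let $\mathcal R$ be the operator on the left side of \eqref{eq:main2}. We have shown that $\tr|\mathcal R-P_0\mathcal RP_0|\lesssim\eta^{1/40}N\Theta$. The remaining entry is fixed by the trace, since
\[
\tr\mathcal R=N(N-1)-N^2-\sum_p\gamma_p^2+\gamma_0(\gamma_0+1)=-\sum_{p\ne0}\gamma_p(\gamma_p+1)=O(\Theta^2)
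\]
and $\Theta^2\le CN^{2/3}\Theta$. This proves \eqref{eq:main2}. Theorem \ref{thm:main} follows, with any $c<\sigma/16000$. \qed

\end{document}
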